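\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fB}{\mathfrak{B}}
\def\d{\mathrm{d}}

\title{Kramers' law for a mechanical Brownian particle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A plate slides along its axis in a double-well potential, and collides elastically with an ideal gas in $\R^3$ whose atoms have mass $\eps$ and temperature $\eps$. Only the initial condition is random. We prove that, as $\eps \to 0$, the successive passage times between the wells are asymptotically independent and exponential. Their rates are given by Kramers' formula, including its friction-dependent prefactor. All recollisions are kept, over times exponentially large in $1/\eps$. The proof combines a dissipation inequality obtained by time reversal, an exact regeneration at the bottom of the wells, and an identity that follows from the invariance of the Gibbs measure.
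\end{abstract}
\maketitle

\section{Introduction}

We study thermally activated barrier crossing in a system governed by Newton's laws alone. Let $V \in C^3(\R)$ satisfy $\min V = 0$ and $\liminf_{|q| \to \infty} V(q)/|q| > 0$. We assume that $V$ has exactly three critical points $a_- < 0 < a_+$, with
$$
V''(a_\pm) = \omega_\pm^2, \qquad V''(0) = -\omega^2, \qquad \omega_\pm, \omega > 0.
$$
Let $\Sigma \subset \R^2$ be a disc of unit area. A plate of unit mass occupies the set $\{Q_t\} \times \Sigma$, and moves along the first axis with velocity $P_t$ under the force $-V'(Q_t)$. We write $X_t = (Q_t,P_t)$, taken right-continuous, and $H_t = P_t^2/2 + V(Q_t)$.

The plate is immersed in a gas of point atoms of mass $\eps$, which do not interact with one another and do not feel $V$. At time $0$, their positions and velocities form a Poisson process independent of $X_0$, with spatial density $\rho/\eps$ and standard Gaussian velocities. The mass density and the pressure of the gas are thus fixed, and its temperature is $\eps$. Collisions are elastic. When an atom with axial velocity $v$ meets the plate, its transverse velocity is unchanged, and $(P,v)$ becomes
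\begin{equation}
\label{coll}
P' = P + \beta (v-P), \qquad v' = P + P' - v, \qquad \text{where } \beta = \frac{2\eps}{1+\eps}.
\end{equation}
The free-molecular friction coefficient of the plate is $\gamma = 4\rho\sqrt{2/\pi}$. \emph{Kramers' rates} are
\begin{equation}
\label{rates}
k_\pm = \frac{\lambda}{\omega} \, \frac{\omega_\pm}{2\pi} \, e^{-(V(0) - V(a_\pm))/\eps}, \qquad \text{where } \lambda = \frac{\sqrt{\gamma^2 + 4\omega^2} - \gamma}{2}.
\end{equation}
We define the passage times by $\tau_0 = 0$ and
$$
\tau_{2j+1} = \inf\{t \ge \tau_{2j} : Q_t \ge a_+/2\}, \qquad \tau_{2j+2} = \inf\{t \ge \tau_{2j+1} : Q_t \le a_-/2\}.
$$
The law of $X_0$ may depend on $\eps$. We call it \emph{regular, of energy at most} $E$, if it has a density bounded by $e^{o(1/\eps)}$ and $\P[H_0 \le E] \to 1$.

\begin{thm}
\label{main}
Let $\rho > 0$. Assume that the law of $X_0$ is regular, of energy at most $E < V(0)$, and that $\P[Q_0 < 0] \to 1$. As $\eps \to 0$, the sequence
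$$
\big( k_- \tau_1, \ k_+(\tau_2 - \tau_1), \ k_-(\tau_3 - \tau_2), \ \ldots \big)
$$
converges in law to a sequence of independent exponential variables of mean $1$.
\end{thm}

One may start, for instance, from the Gibbs law conditioned on $\{Q_0 < 0\}$, or from any state of the left well specified up to a precision $\eps^{100}$. The same rates describe the system in equilibrium. Let $\mu$ be the law of the whole system when $X_0$ has density $Z^{-1} e^{-(p^2/2+V(q))/\eps}$. We also write $\mu[\cdot]$ for expectations. Let $K(t)$ be the number of upcrossings of $[a_-/2,a_+/2]$ by $Q$ during $[0,t]$.

\begin{thm}
\label{freq}
The limit of $\mu[K(t)]/t$ as $t \to \infty$ exists, and is equivalent to $k_- \, \mu[Q_0 < 0]$ as $\eps \to 0$.
\end{thm}

Kramers \cite{kra} obtained (\ref{rates}) from the Langevin equation, and the formula has since become a foundation of reaction rate theory \cite{htb}. For stochastic dynamics it is now a theorem. See \cite{begk} for the overdamped case, and \cite{hhs,lrs} for, respectively, the spectral gap and the mean transition time of the underdamped one.

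The Langevin equation can in turn be derived from collisions with an ideal gas, as was shown by Holley \cite{hol} and by D\"urr, Goldstein and Lebowitz \cite{dgl}. Extensions and related limits are in \cite{kl,dlls,bgs,bl}. These derivations concern the time scale on which the velocity relaxes, so they do not reach the first passage over the barrier. Moreover, the Langevin equation does not describe that passage. While the plate climbs or descends, its speed is comparable to that of the atoms. The drag is then nonlinear, and recollisions contribute at leading order. Their effect on the macroscopic motion is studied in \cite{cls,cmp}.

For Hamiltonian systems, transition frequencies can be expressed as fluxes with a dynamical correction \cite{cha,tv}, and Pollak \cite{pol} computed this correction for a parabolic barrier coupled to harmonic oscillators. The closest rigorous work we know is that of Tasaki \cite{tas}. For a colloidal particle in a Hamiltonian solvent, he proved detailed balance and the Arrhenius form of short-time transition probabilities. He left aside the Markov property of the jumps, and pointed out the difficulty of reaching the subleading factor in Kramers' formula (notes 6 and 9 in \cite{tas}). Theorem~\ref{main} settles both questions for the ideal gas, at every density. To our knowledge, it is the first proof of Kramers' law for a mechanical Brownian particle. We do use that the plate has a single degree of freedom, and we do not address the convergence of the moments of $k_- \tau_1$.

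Here is the scheme of the proof. We never estimate the probability of climbing the barrier. The invariance of $\mu$ gives an exact relation, equation (\ref{identity}) below, between the law of the passage times for a plate started in the well and for a plate started at the top. Suppose that the second plate falls into one of the wells, and then forgets its past in a time $e^{o(1/\eps)}$. The relation becomes a closed equation, whose only solution is the exponential law with rate (\ref{rates}). This relation is a form of the reactive flux formula \cite{cha,tv}, and is close to the one between hitting and return times \cite{hlv}. Identifying a limit by evaluating a stationary expectation in two ways, once loss of memory is known, is a technique also used for trap models in \cite{mou}.

Three facts must then be established. First, at small speed $r$, the memory of the gas only produces a force of order $r^2$. The choice of the well is therefore made by a linear Langevin equation. Second, at speeds of order $1$, the plate loses energy in spite of recollisions. We prove this by observing only the fast collisions, forwards and backwards in time, in the spirit of \cite{lz}. Third, the plate must forget its past. Since an error of order $\eps$ in the energy changes a crossing probability by a factor of order $1$, we prove an exact regeneration. We use a Markovian description of the atoms that can reach the plate, as in \cite{glr,psv}, together with the splitting technique of \cite{num}.

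Section~\ref{s:lines} describes the gas. The three facts above occupy sections~\ref{s:small} to~\ref{s:memory}, and the theorems are proved in section~\ref{s:concl}. An appendix recalls the construction of the dynamics. Throughout, $\eps$ is small, the positive constants $c,C$ do not depend on $\eps$, and ``with high probability'' means with probability tending to $1$ as $\eps \to 0$.

\section{The gas as a process of lines}
\label{s:lines}

The transverse motion of an atom is free at all times. The set of $t \in \R$ at which its transverse position lies in $\Sigma$ is therefore an interval $I = [b,b+\ell]$ that does not depend on the plate. We discard the atoms for which $I$ is empty. The other ones are said to be \emph{born} at time $b$, and \emph{alive} during $I$. The \emph{line} of an atom is the triple $(x,v,I)$, where $t \mapsto x+vt$ is its free axial trajectory.

Let $\varphi$ be the standard Gaussian density on $\R$. The lines form a Poisson process $\Pi$ of intensity
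$$
\frac{\rho}{\eps} \, \d x \, \varphi(v) \d v \, \d b \, \Lambda(\d \ell),
$$
where $\Lambda$ is a finite measure. The measure $\ell \Lambda(\d \ell)$ is the law of the lifetime of an atom whose transverse position is uniform in $\Sigma$. A lifetime larger than $L$ requires a transverse speed smaller than $C/L$. Hence
\begin{equation}
\label{life}
\int \ell \, \Lambda(\d \ell) = 1, \qquad \int_{\ell \ge L} \ell \, \Lambda(\d \ell) \le \frac{C}{L^2}, \qquad \int_{\ell \ge L} \ell^2 \, \Lambda(\d \ell) \le \frac{C}{L}.
\end{equation}

A line is \emph{explored} by time $t$ if $x + vs = Q_s$ for some $s \in I \cap [0,t]$. The explored points of $\Pi$ are exactly the atoms that have hit the plate. Together with $X_0$, they determine the motion up to time $t$. By the strong Markov property of Poisson processes (see for instance \cite{zuy}), given this information, $\Pi$ is still Poisson on the unexplored set. The change of variables $x = Q_t - vt$ then shows that \emph{first collisions} occur with stochastic intensity
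\begin{equation}
\label{intensity}
\frac{\rho}{\eps} \, |v - P_{t-}| \, \varphi(v) \, \1_{\{t \in I\}} \, \1_{\{\text{line not explored before } t\}} \ \d t \, \d v \, \d b \, \Lambda(\d \ell).
\end{equation}
The other collisions are called \emph{recollisions}. We will often use the following remark.
\begin{equation}
\label{average}
\parbox{0.85\textwidth}{If a free trajectory meets the plate at two different times, then its axial velocity is the average of $P$ between these times.}
\end{equation}

The next statement is classical, see the appendix.

\begin{prop}
\label{gibbs}
The dynamics is $\mu$-almost surely well defined, with finitely many collisions in bounded time intervals. The measure $\mu$ is invariant under time shifts and under time reversal. For any $E$, the mean number per unit time of collisions after which $H > E$ is at most $\rho \eps^{-1} \mu[(1+|P_0|) \1_{\{H_0 > E\}}]$.
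\end{prop}

Since $Z$ is of order $\eps$, it follows that for each fixed $E$,
\begin{equation}
\label{supH}
\mu\Big[\sup_{[0,t]} H > E\Big] \le C (1+t) \eps^{-2} e^{-E/\eps}.
\end{equation}
Moreover, for a regular initial law,
\begin{equation}
\label{dom}
\P[\ \cdot \ , \, H_0 \le E] \le e^{(E+o(1))/\eps} \, \mu[\, \cdot \,].
\end{equation}
We say that the plate is \emph{tame} on a time interval if $H \le V(0)+1$ there. In this case, $Q$ is bounded and $|P| \le U := \sqrt{2V(0)+2}$.

\section{Small velocities}
\label{s:small}

Let $M_t$ be the sum of the jumps of $P$ due to first collisions in $[0,t]$, minus its compensator. For given $s \ge 0$ and $r > 0$, we write $s_r = \max(s-r^{-2},0)$.

\begin{prop}
\label{langevin}
Let $T, \delta > 0$. There exist $c,C$ such that, for any $s \ge 0$ and $r \in [\sqrt{\eps},1]$, the following holds outside an event of probability at most $C e^{-cr^2/\eps}$. For every $t \in [s,s+T]$ such that
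\begin{equation}
\label{hyp}
\text{the plate is tame on } [0,t), \quad \text{and} \quad |P| \le r \text{ on } [s_r,t),
\end{equation}
one has $|M_t - M_s| \le \delta r$ and
$$
\Big| P_t - P_s + \int_s^t \big(V'(Q) + \gamma P\big) - (M_t - M_s) \Big| \le C r^2.
$$
This remains true if one deletes from $\Pi$ a deterministic set of finite intensity, made of lines with $|v| \le r^{2/3}$ or $\ell \ge r^{-2}$.
\end{prop}

\begin{proof}
We stop all processes as soon as (\ref{hyp}) fails. By (\ref{intensity}), the drift due to first collisions is
$$
\frac{2\rho}{1+\eps} \int (v-P_t) \, |v-P_t| \, \varphi(v) \, \theta_t(v) \, \d v,
$$
where $\theta_t(v) \in [0,1]$ is the proportion of the lines through $(t,Q_t)$ with velocity $v$ that are neither deleted nor previously explored. By (\ref{average}), a line with $|v| > r$ and $\ell < r^{-2}$ cannot have been explored. Hence (\ref{life}) gives $1 - \theta_t(v) \le C r^4$ for $|v| > r^{2/3}$. The velocities $|v| \le r^{2/3}$ contribute $O(r^2)$, whatever $\theta_t$ is. Since
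$$
\int (v-p)\,|v-p|\,\varphi(v) \, \d v = -2p\sqrt{2/\pi} + O(|p|^3),
$$
the drift equals $-\gamma P_t + O(r^2)$.

For $|\xi| \le 1/\eps$, the exponential compensator of $\xi M$ grows at rate at most
$$
\frac{\rho}{\eps} \int \big(e^{\xi \beta u} - 1 - \xi \beta u\big) |u| \, \varphi(P_t+u) \, \d u \le C \xi^2 \eps.
$$
The maximal inequality, with $\xi = \pm c r/\eps$, gives the bound on $M$.

Consider now an atom that recollides during $(s,t]$. Let $\sigma$ be the time of its first collision, and $m = \sup_{[\sigma,t)} |P|$. At each recollision, its incoming axial speed is at most $m$ by (\ref{average}), and its outgoing one is at most $3m$ by (\ref{coll}). The momenta it gives to the plate form a telescopic sum. Its recollisions in $(s,t]$ therefore contribute at most $4 \eps m$ in total, however many they are. We count these atoms according to their first collision.

If $\sigma < s_r$, then $\ell \ge s - \sigma$. By (\ref{life}), the total compensator of first collisions of this kind is at most $C\eps^{-1} \int_{r^{-2}}^\infty y^{-2} \d y = C r^2/\eps$.

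If $\sigma \ge s_r$, then the atom left its first collision with $|v'| \le r$, so it arrived with $|v| \le 3r$. Again $\ell \ge s-\sigma$. The total compensator of first collisions of this kind is at most
$$
\frac{Cr^2}{\eps} \Big( T + \int_0^\infty \min(1,y^{-2}) \, \d y \Big).
$$

A counting process whose compensator is bounded by $n$ exceeds $3n$ with probability at most $e^{-n}$. Outside an event of the required probability, there are thus at most $Cr^2/\eps$ recolliding atoms. Since $m \le U$, their contribution is $O(r^2)$.
\end{proof}

Let $z$ be a critical point of $V$, and let $A_z(q,p) = (p, -V''(z) q - \gamma p)$. Fix a norm on $\R^2$ with $\|(q,p)\| \ge |p|$, and write $X^z = (Q-z,P)$. Proposition~\ref{langevin} and the variation of constants formula give the following. For any $T,\delta$, there is $r_0 > 0$ such that for $r \in [\sqrt{\eps},r_0]$ and $s \ge 0$, outside an event of probability $Ce^{-cr^2/\eps}$,
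\begin{equation}
\label{linear}
\big\| X^z_t - e^{(t-s)A_z} X^z_s \big\| \le \delta r
\end{equation}
for every $t \in [s,s+T]$ such that the plate is tame on $[0,t)$ and $\|X^z\| \le r$ on $[s_r,t)$. These conditions do not involve time $t$ itself. So if they hold for $t = s$, and if (\ref{linear}) forces $\|X^z_t\| < r$, then (\ref{linear}) holds on all of $[s,s+T]$.

We use (\ref{linear}) with the following choices.
\begin{itemize}
\item At $z = a_\pm$, the norm is a multiple of $(\omega_\pm^2 q^2 + p^2)^{1/2}$ that dominates $\max(|q|,|p|)$. Then $\|e^{tA_z}\| \le 1$ for $t \ge 0$. We take $\delta = 1/16$, and $T = T_0$ such that $\|e^{T_0 A_z}\| \le 1/8$.
\item At $z = 0$, the norm is $\max(|p+(\lambda+\gamma)q|, |p - \lambda q|)$. We take $\delta = 1/32$ and $T = T_1 := \lambda^{-1} \log 4$.
\end{itemize}
We fix $r_0 < 1$ suitable for the three points. We take it so small that, on each set $\{\|X^z\| \le r_0\}$, one has $H \le V(0)+1$ and $Q \ne a_\pm/2$. We also set
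$$
r_1 = \eps^{3/8}, \qquad w = r_1^{2/3} = \eps^{1/4}.
$$
For $a \in \{a_-,a_+\}$, we say that the plate is \emph{$r$-settled at $a$ at time $s$} if it is tame on $[0,s]$, if $\|X^a\| \le r$ on $[s_r,s]$, and if $\|X^a_s\| \le r/2$.

\begin{prop}
\label{stable}
Let $s,t \ge 0$ and $r \in [r_1,r_0]$.
\begin{enumerate}
\item Outside an event of probability $C(1+t)e^{-cr^2/\eps}$, a plate that is $r$-settled at time $s$ satisfies $\|X^a\| \le r$ on $[s,s+t]$ and $\|X^a\| \le r/4$ on $[s+T_0,s+t]$.
\item The probability that the plate is $r_0$-settled at time $s$, but not $r_1$-settled at time $s+1/\eps$, tends to $0$ uniformly in $s$.
\end{enumerate}
Both statements remain true if one deletes a deterministic set of finite intensity, made of lines with $|v| \le w$ or $\ell \ge r_1^{-2}$.
\end{prop}

\begin{proof}
By (\ref{linear}), $\|X^a\| \le r/2 + r/16$ on $[s,s+T_0]$, and $\|X^a_{s+T_0}\| \le r/8$. In particular the plate is again $r$-settled at time $s+T_0$. On the following intervals of length $T_0$, we get $\|X^a\| \le r/8 + r/16$. This proves the first part. It also shows that at time $s + T_0 + 4r^{-2}$, the plate is $r'$-settled for any $r' \in [r/2,r]$. We can thus go from $r_0$ to $r_1$ in a time $O(r_1^{-2}) = o(1/\eps)$, and then apply the first part with $r = r_1$.
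\end{proof}

\section{Dissipation}
\label{s:dissip}

Let $t_\eps = (\log \eps)^2$. We denote by $\cE_\pm$ the event that the plate is $r_0$-settled at $a_\pm$ at time $t_\eps$. In this section, the initial law is regular, of energy at most $E \le V(0)+1/2$. By (\ref{supH}) and (\ref{dom}), the plate is tame on $[0,t_\eps]$ with high probability.

\begin{prop}
\label{dissip}
There is $c_0 > 0$, depending only on $V$ and $\rho$, such that for any $\eta > 0$, with high probability,
$$
V(Q_t) + c_0 \int_0^t P_s^2 \, \d s \le E + \eta \qquad \text{for all } t \le t_\eps.
$$
\end{prop}

\begin{proof}
Call a collision \emph{fast} if its incoming relative velocity $u = v-P$ satisfies $2U+1 \le |u| \le 2U+2$. As long as the plate is tame, this implies $|v| > U$. By (\ref{average}), a fast collision is then a first collision, and the last indicator in (\ref{intensity}) equals $1$. Define
$$
\Gamma_t = \eps \sum_{\text{fast collisions in } [0,t]} \frac{P+P'}{2} \, \mathrm{sgn}(u), \qquad W_t = \int_0^t P_s^2 \, \d s.
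$$
For $\xi \in (0,1)$, the exponential compensator of $\xi \Gamma/\eps$ grows at rate $L(P_t)/\eps + O(1)$, where
$$
L(p) = \rho \int_{2U+1}^{2U+2} \Big[ (e^{\xi p} - 1) \varphi(u+p) + (e^{-\xi p} - 1) \varphi(u-p) \Big] u \, \d u.
$$
As $\varphi(u-p) - \varphi(u+p) = 2\varphi(u) e^{-p^2/2} \sinh(up)$, we have $L(p) \le (-c\xi + C\xi^2) p^2$ for $|p| \le U$. We fix $\xi$ so small that $L(p) \le -c_0 p^2$ for some $c_0 > 0$. Let $\mathcal{T}$ be the event that the plate is tame on $[0,t]$. The exponential martingale gives
\begin{equation}
\label{forward}
\E\big[ e^{(\xi \Gamma_t + c_0 W_t)/\eps} \, \1_{\mathcal{T}} \ \big| \ X_0 \big] \le e^{Ct}.
\end{equation}
Multiplying by $e^{H_0/\eps}$ and integrating over $\{H_0 \le V(0)+1\}$, we get
$$
\mu\big[ e^{(H_0 + \xi \Gamma_t + c_0 W_t)/\eps} \, \1_{\mathcal{T}} \big] \le C \eps^{-1} e^{Ct}.
$$

We now reverse time on $[0,t]$. A collision $(P,v) \to (P',v')$ becomes $(-P',-v') \to (-P,-v)$. Its incoming relative velocity is $P' - v' = u$, which is unchanged, while $P+P'$ changes sign. Hence $\Gamma_t$ becomes $-\Gamma_t$ and $H_0$ becomes $H_t$, whereas $W_t$ and $\mathcal{T}$ are preserved. By Proposition~\ref{gibbs},
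\begin{equation}
\label{backward}
\mu\big[ e^{(H_t - \xi \Gamma_t + c_0 W_t)/\eps} \, \1_{\mathcal{T}} \big] \le C \eps^{-1} e^{Ct}.
\end{equation}
Let $t \le t_\eps$. We apply Markov's inequality to (\ref{forward}), and to (\ref{backward}) combined with (\ref{dom}). On $\mathcal{T} \cap \{H_0 \le E\}$, outside an event of $\P$-probability $e^{-c/\eps}$,
$$
\xi \Gamma_t + c_0 W_t \le \eta/3 \qquad \text{and} \qquad H_t - \xi \Gamma_t + c_0 W_t \le E + \eta/3.
$$
We add these inequalities, and take a union bound over the multiples $t$ of $\eps$. The claim follows, since $V(Q)$ and $W$ are Lipschitz in time when the plate is tame.
\end{proof}

\begin{prop}
\label{settle}
Let $\eta > 0$. The probability that $Q \le -\eta$ on $[t_\eps/3,t_\eps]$ and that $\cE_-$ fails tends to $0$. The symmetric statement holds for $\cE_+$.
\end{prop}

\begin{proof}
We first check that $P$ is asymptotically equicontinuous on $[0,t_\eps]$. Fix $\delta > 0$, and consider an interval $(s,s+\iota]$, with $\iota$ small and $s$ a multiple of $\iota$. While the plate is tame, the sum of $1+|v-P|$ over the first collisions in this interval has an exponential moment at most $e^{C\iota/\eps}$. For $\iota$ small, it exceeds $\delta/\eps$ with probability at most $e^{-c/\eps}$.

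An atom that collided before $s$ and recollides in the interval has axial speed at most $U$ at time $s$. It is thus alive and within axial distance $2U\iota$ of $Q_s$. Under $\mu$, the number of atoms with the last two properties is Poisson with mean $4\rho U \iota/\eps$. It exceeds $\delta/\eps$ with probability at most $(4e\rho U\iota/\delta)^{\delta/\eps}$, which is smaller than $e^{-(E+1)/\eps}$ for $\iota$ small. We transfer this bound to $\P$ using (\ref{dom}).

As seen in the proof of Proposition~\ref{langevin}, the recollisions of one atom contribute at most $4\eps U$. Hence, with high probability, the oscillation of $P$ on each of these intervals is at most $C(\delta + \iota)$.

Now fix a small $r > 0$. By equicontinuity, each time at which $|P| > r$ belongs to an interval of fixed length on which $|P| > r/2$. By Proposition~\ref{dissip}, these times can be covered by a bounded number of unit intervals. With high probability, there is thus an integer $s$ such that $[s-r^{-2},s+1] \subset [t_\eps/3,2t_\eps/3]$, and $|P| \le r$ on this interval.

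Proposition~\ref{langevin}, with $T = \delta = 1$ and a union bound over $s$, gives $|V'(Q_s)| \le Cr$. If $Q_s \le -\eta$, this forces $|Q_s - a_-| \le Cr$, with $C$ depending on $\eta$. Therefore $\|X^{a_-}\| \le Cr(1+r_0^{-2})$ on $[s-r_0^{-2},s]$. For $r$ small enough, the plate is $r_0$-settled at time $s$, and Proposition~\ref{stable} shows that it still is at time $t_\eps$.
\end{proof}

Under the hypotheses of Theorem~\ref{main}, these two propositions yield
\begin{equation}
\label{start}
\P[\cE_-, \ \tau_1 > t_\eps] \longrightarrow 1.
\end{equation}

\section{The top of the barrier}
\label{s:top}

Let $\Phi$ be the standard Gaussian distribution function, and
$$
\kappa(x,p) = \Phi\Big( \sqrt{\lambda/\gamma} \, \big(p + (\lambda+\gamma)x\big) \Big).
$$
Let $\cE_+'$ be the event that $\cE_+$ holds and $Q > a_-/2$ on $[0,t_\eps]$. Define $\cE_-'$ symmetrically.

\begin{prop}
\label{top}
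Assume that $X_0/\sqrt{\eps}$ has a density that is uniformly bounded and converges in $L^1$ to $g$. Then
$$
\P[\cE_+'] \longrightarrow \int g \kappa, \qquad \P[\cE_-'] \longrightarrow \int g (1-\kappa).
$$
\end{prop}

\begin{proof}
We first apply Proposition~\ref{langevin} with $s = 0$ and $r = r_1$, up to the exit time of $\{\|X\| \le r_1\}$. The error term is $O(r_1^2) = o(\sqrt{\eps})$. Before the exit time, the bracket of $M/\sqrt{\eps}$ grows at rate
$$
\frac{\rho \beta^2}{\eps^2} \int |v-P_t|^3 \varphi(v) \theta_t(v) \, \d v = 4\rho \int |v|^3 \varphi(v) \, \d v + o(1) = 2\gamma + o(1).
$$
On bounded time intervals, the expected sum of the cubes of its jump sizes is $O(\sqrt{\eps})$. We continue it after the exit time by an independent Brownian motion of variance $2\gamma$, and apply the martingale central limit theorem \cite[Theorem 7.1.4]{ek}. By variation of constants, the exit time tends to infinity in probability, and $X/\sqrt{\eps}$ converges in law, locally uniformly, to the solution of
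$$
\d x = p \, \d t, \qquad \d p = (\omega^2 x - \gamma p) \, \d t + \sqrt{2\gamma} \, \d B,
$$
with initial density $g$. Here $B$ is a standard Brownian motion.

Let $G = P + (\lambda+\gamma) Q$ and $D = P - \lambda Q$. Since $\lambda(\lambda+\gamma) = \omega^2$, these coordinates diagonalize $A_0$, with eigenvalues $\lambda$ and $-(\lambda+\gamma)$. For the limit process, the second coordinate is an Ornstein--Uhlenbeck process. The first one, multiplied by $e^{-\lambda t}$, converges almost surely to its initial value plus an independent centred Gaussian of variance $\gamma/\lambda$. This limit is positive with probability $\int g\kappa$.

Say that an integer $j$ is \emph{good} if $m_j := G_{jT_1}$ is positive and
$$
|D_{jT_1}| \le m_j/2, \qquad \sup_{t \le jT_1} \|X_t\| \le 2 m_j.
$$
By what precedes, for any $n \ge 1$ there is $j_0$ such that, for $\eps$ small, with probability at least $\int g\kappa - 1/n$, the integer $j_0$ is good and $n\sqrt{\eps} \le m_{j_0} \le r_0/16$.

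Suppose that $j$ is good and $m_j \le r_0/16$. Take $r$ of the form $2^i\sqrt{\eps}$ with $8m_j \le r < 16 m_j$. If (\ref{linear}) applies with $s = jT_1$ and this $r$, then its error is at most $m_j/2$, so that
$$
3.5 \, m_j \le m_{j+1} \le 4.5 \, m_j, \qquad |D_{(j+1)T_1}| \le m_j, \qquad \sup_{t \le (j+1)T_1} \|X_t\| \le 4.5 \, m_j.
$$
Hence $j+1$ is good. Moreover, $Q = (G-D)/(2\lambda+\gamma)$ has increased by at least $m_j/(2\lambda+\gamma)$. At step $j_0+l$, only the values $r \ge 3^l n \sqrt{\eps}$ are needed. The sum of $Ce^{-cr^2/\eps}$ over $l \ge 0$ and over these dyadic $r$ is at most $Ce^{-cn^2}$.

We iterate until $m_j$ exceeds $r_0/16$. The last step starts from $m_j \ge r_0/72$. With probability at least $\int g\kappa - 1/n - Ce^{-cn^2}$, we thus find a time $\sigma = O(|\log \eps|)$ such that
$$
\|X\| \le r_0 \text{ on } [0,\sigma], \qquad Q_\sigma > 0, \qquad \int_0^\sigma P_t^2 \, \d t \ge c_1,
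$$
where $c_1 > 0$ is a constant. The initial law is regular, of energy at most $V(0)+\eta$ for any $\eta > 0$. By Proposition~\ref{dissip}, we may assume that $V(Q) \le V(0) - c_0 c_1/2$ on $[\sigma,t_\eps]$. Then $Q$ stays positive and bounded away from $0$ on this interval, and Proposition~\ref{settle} applies.

Letting $n \to \infty$, we get $\liminf \P[\cE_+'] \ge \int g \kappa$. Symmetrically, $\liminf \P[\cE_-'] \ge \int g(1-\kappa)$. The two events are disjoint, so the proof is complete.
\end{proof}

\section{Loss of memory}
\label{s:memory}

Fix $R$ such that $V > 2V(0)+3$ outside $(-R,R)$, and let $\zeta$ be the exit time of $Q$ from $(-R,R)$. A line is \emph{relevant} if it meets $[-R,R]$ while alive. Only relevant atoms can hit the plate before $\zeta$.

For $t < \zeta$, let $Y_t$ consist of $X_t$ together with the axial positions, axial velocities and remaining lifetimes of the relevant atoms alive at time $t$. From time $\zeta$ on, $Y_t$ is a cemetery state. Let $\cG_t$ be generated by $X_0$ and the lines born before $t$. The lines born after $t$ are independent of $\cG_t$, and their law is shift invariant. Hence $Y$ is a time-homogeneous Markov process for $(\cG_t)$.

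\begin{prop}
\label{regen}
There are probability measures $\nu_\pm$, carried by states with $|Q - a_\pm| \le w$, and a time $s_\eps = e^{o(1/\eps)}$, with the following property. For any absolutely continuous law of $X_0$, one can construct on an extended probability space a time $S \in (t_\eps,\infty]$ such that:
\begin{enumerate}
\item outside an event of vanishing probability, $\cE_\pm$ implies that $S \le s_\eps$ and that $\|X^{a_\pm}\| \le r_0$ on $[t_\eps,S]$;
\item on $\cE_\pm \cap \{S < \infty\}$, conditionally on $\cG_{t_\eps}$ and $S$, the process $(Y_{S+t})_{t \ge 0}$ is distributed as $Y$ started from $\nu_\pm$.
\end{enumerate}
\end{prop}

The events $\cE_\pm$ are disjoint and belong to $\cG_{t_\eps}$, so we treat one of them, and drop the signs. Let
$$
\Theta = \eps^{-2}, \qquad h = \eps^{1/16}, \qquad \fB = \{(q,p) : |q-a| \le w/4, \ |p| \le w/4\}.
$$
We cut time into blocks $[t_j,t_{j+1})$, where $t_j = t_\eps + 4j\Theta$. When discussing block $j$, we write $s = t_j + 2\Theta$ and $s' = s+h$. Let $\cN_j$ be the set of relevant lines born during block $j$ that satisfy one of these two conditions:
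\begin{itemize}
\item $\ell > \Theta$;
\item $|v| \le w$, the line is alive at some time of $[s,s']$, and it meets $[a-w,a+w]$ while alive.
\end{itemize}
By (\ref{life}), the intensity of $\cN_j$ is at most
\begin{equation}
\label{void}
\frac{C\Theta}{\eps} \int_{\ell > \Theta} (1+\ell) \, \Lambda(\d \ell) + \frac{Cw^2}{\eps} \int (1+\ell)(\ell+h) \, \Lambda(\d \ell) \le C\eps^{-1/2}.
\end{equation}
We introduce the events
\begin{align*}
N_j &= \{\Pi \cap \cN_j = \emptyset\}, \\
O_j &= \{\text{no relevant atom born before } t_j \text{ is alive at time } t_j + \Theta\}, \\
B_j &= \{\zeta > s, \text{ and } \|X^a\| \le r_1 \text{ on } [s-\Theta,s]\}.
\end{align*}
Note that $N_j$ is independent of $\cG_{t_j}$, and that $O_j \in \cG_{t_j}$. We call block $j$ \emph{favourable} if $O_j$ holds and $\P[B_j \mid \cG_{t_j}, N_j] \ge 1/2$. We postpone the proof of the next lemma.

\begin{lem}
\label{minor}
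There are a probability measure $\nu$, carried by states with $X \in \fB$, and a number $\mathsf{p} \ge \exp(-C\eps^{-15/16})$, such that
$$
\P[Y_{t_{j+1}} \in \cdot \mid \cG_{t_j}] \ge \mathsf{p} \, \nu
$$
whenever block $j$ is favourable. They depend neither on $j$ nor on the law of $X_0$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{regen}]
Let $J = \lceil \exp(\eps^{-31/32}) \rceil$ and $s_\eps = t_J$. By (\ref{life}),
$$
\P[O_j^c] \le \frac{C}{\eps} \int_{\ell > \Theta} (1+\ell) \, \ell \, \Lambda(\d \ell) \le C\eps.
$$
Conditioning on $N_j$ amounts to deleting $\cN_j$, which Proposition~\ref{stable} allows. By this proposition, up to an event of vanishing probability, $\cE$ implies that the plate is $r_0$-settled at time $t_j$, then $r_1$-settled at time $t_j + 1/\eps$, and finally that $B_j$ holds. Thus $\P[\cE \cap B_j^c \mid N_j] \to 0$ uniformly in $j < J$. By Markov's inequality,
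$$
\P[\cE, \text{ block } j \text{ is not favourable}] \le \P[O_j^c] + 2 \, \P[\cE \cap B_j^c \mid N_j] \longrightarrow 0,
$$
again uniformly. So, up to an event of vanishing probability, $\cE$ implies that at least half of the first $J$ blocks are favourable.

On $\cE$, using independent coins, we declare a favourable block $j$ \emph{successful} with probability equal to the density of $\mathsf{p}\nu$ with respect to $\P[Y_{t_{j+1}} \in \cdot \mid \cG_{t_j}]$, evaluated at $Y_{t_{j+1}}$. Given $\cG_{t_j}$ and the previous coins, a favourable block is successful with probability $\mathsf{p}$, and in this case $Y_{t_{j+1}}$ has law $\nu$. Let $S$ be the end of the first successful block. The second claim is the Markov property. The first one follows from $(1-\mathsf{p})^{J/2} \to 0$ and from Proposition~\ref{stable} with $r = r_0$.
\end{proof}

To prove Lemma~\ref{minor}, we need to steer the plate. Let $\vartheta$ be the uniform law on $\{\|X^a\| \le r_1/2\}$.

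\begin{lem}
\label{steer}
Let $\rho' \in [\rho/2,\rho]$. Consider the Markov process that follows $\dot{Q} = P$, $\dot{P} = -V'(Q)$, and jumps from $P$ to $P + \beta u$ at rate
\begin{equation}
\label{jump}
\frac{\rho'}{\eps} \, |u| \, \varphi(P+u) \, \1_{\{|P+u| > w\}} \, \d u.
\end{equation}
If $\|X^a_0\| \le r_1$, then
$$
\P[X \text{ stays in } \fB \text{ during } [0,h], \ X_h \in \cdot \,] \ge \exp(-C\eps^{-15/16}) \, \vartheta.
$$
\end{lem}

\begin{proof}
Let $n \in [w/\eps,2w/\eps]$ be an even integer. We consider paths with exactly $2n$ jumps, at times $\sigma_1 < \cdots < \sigma_{2n}$, the first $n$ in $[0,h/4]$ and the last $n$ in $[3h/4,h]$. Their sizes are
$$
\xi_i = (-1)^i \eps + y_i + \begin{cases} \alpha_1/n & \text{if } i \le n, \\ \alpha_2/n & \text{if } i > n, \end{cases}
$$
where $y \in [0,\eps^2]^{2n}$ and $\alpha \in [-w/10,w/10]^2$. Thus $\eps/2 \le |\xi_i| \le 2\eps$. The partial sums of the $\xi_i$ are at most $w/5 + o(w)$ in absolute value, and the force is $O(w)$ in $\fB$. These paths therefore stay in $\fB$.

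Fix the times and $y$. Since $r_1/h = o(w)$, we have, uniformly,
$$
\Big( \frac{Q_h - a}{h}, \, P_h \Big) = (b_1 \alpha_1 + b_2 \alpha_2, \ \alpha_1 + \alpha_2) + o(w),
$$
where $b_1 \ge 3/4$ and $b_2 \le 1/4$ are the averages of $1 - \sigma_i/h$ over the two groups. The linear part has a uniformly bounded inverse. In these coordinates, the support of $\vartheta$ lies within $o(w)$ of the origin. By Brouwer's fixed point theorem, the image of $\alpha \mapsto X_h$ contains this support. By Gronwall's lemma, this map is $C$-Lipschitz, so it increases areas by at most a constant factor. For any Borel set $A$, we obtain
\begin{equation}
\label{area}
\mathrm{Leb}\{\alpha : X_h \in A\} \ge c \, r_1^2 \, \vartheta(A).
\end{equation}

Our jumps have $1/4 \le |u| \le 2$. For such jumps, the rate (\ref{jump}) has density at least $1$ in the variable $\xi = \beta u$. The total jump rate in $\fB$ is at most $C/\eps$. On our paths, the joint density of the jump times and sizes is therefore at least $e^{-Ch/\eps}$. The set of allowed times has volume at least $(h/4n)^{2n} \ge \eps^{2n}$. For fixed $\alpha$, the map $y \mapsto \xi$ is a translation. Averaging over $\alpha$, which ranges in a set of area less than $1$, and using (\ref{area}), we find that the probability in the statement, evaluated on $A$, is at least
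$$
e^{-Ch/\eps} \, \eps^{2n} \, \eps^{4n} \, c \, r_1^2 \, \vartheta(A).
$$
This suffices, because $h/\eps = \eps^{-15/16}$ and $n \le 2\eps^{-3/4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{minor}]
We condition on $\cG_{t_j}$ and on $N_j$, and explore the lines born after $t_j$ as in section~\ref{s:lines}. Assume that $O_j$ and $B_j$ hold. Every relevant atom alive at some time of $[s,t_{j+1}]$ then has lifetime at most $\Theta$, and was born after $s - \Theta$.

\emph{Between $s$ and $s'$.} Suppose that $X$ has not left $\fB$ since time $s$, and hence since time $s-\Theta$. Consider a relevant atom alive at some time of $[s,s']$. If its line has $|v| \le w$, then by $N_j$ it stays away from $[a-w,a+w]$ while alive, and does not meet the plate. If $|v| > w$, then by (\ref{average}) its line meets the plate at most once. After this collision, the atom has axial speed larger than $w/2$, and cannot come back.

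Until it leaves $\fB$, the plate is therefore exactly the Markov process of Lemma~\ref{steer}, with $\rho' = \rho \int_{\ell \le \Theta} \ell \, \Lambda(\d \ell)$.

\emph{Between $s'$ and $t_{j+1}$.} Condition further on the exploration up to $s'$. Suppose that $X$ has stayed in $\fB$, and let $q = Q_{s'}$. Let $\cL(q)$ be the set of relevant lines outside $\cN_j$, born during the block, that are
\begin{itemize}
\item either born after $s'$,
\item or alive at time $s'$, with $|v| > w$, and moving towards $q$ at that time.
\end{itemize}
None of these lines has been explored, since $|P| \le w/4$ on $[s-\Theta,s']$. Hence $\Pi$ is Poisson on $\cL(q)$, with its original intensity.

Any other relevant atom alive at time $s'$ either moves away from the plate at axial speed larger than $w/2$, or stays away from $[a-w,a+w]$ while alive. It cannot hit the plate as long as $X \in \fB$, and it is dead by time $t_{j+1}$. The event that $X$ stays in $\fB$ during $[s',t_{j+1}]$, and the value of $Y_{t_{j+1}}$ on this event, are thus functions of $X_{s'}$ and $\Pi \cap \cL(q)$ only. Let $\nu'$ be the resulting sub-probability law of $Y_{t_{j+1}}$ when $X_{s'}$ has law $\vartheta$. It does not depend on the past and, by shift invariance, it does not depend on $j$.

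To evaluate its mass, start a plate at time $s'$ with law $\vartheta$, in a new gas. From this gas, delete $\cN_j$ and the relevant lines born before $t_j$ and alive at $s'$. The latter have $\ell > \Theta$. Here too, only the lines of $\cL(q)$ can hit the plate before it leaves $\fB$ or reaches time $t_{j+1}$. The mass of $\nu'$ is thus the probability that this plate stays in $\fB$ until $t_{j+1}$. As the plate is initially $r_1$-settled, Proposition~\ref{stable} shows that this mass is at least $1/2$.

Let $\nu$ be the normalization of $\nu'$. For a favourable block, we have shown that
$$
\P[Y_{t_{j+1}} \in \cdot \mid \cG_{t_j}] \ge \P[N_j] \cdot \frac{1}{2} \cdot \exp(-C\eps^{-15/16}) \cdot \frac{1}{2} \, \nu.
$$
By (\ref{void}), $\P[N_j] \ge \exp(-C\eps^{-1/2})$, and the lemma follows.
\end{proof}

\section{Conclusion}
\label{s:concl}

Let $\chi$ be a smooth non-increasing function, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. We write $\chi_t = \chi(Q_t/\sqrt{\eps})$, and $\dot{\chi}_t$ for its time derivative. Let $z_\eps = \eps Z^{-1} e^{-V(0)/\eps}$. Laplace's method and (\ref{rates}) give
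\begin{equation}
\label{laplace}
k_- \, \mu[\chi_0] \sim k_- \, \mu[Q_0 < 0] \sim \frac{\lambda}{\omega} \, z_\eps.
\end{equation}
For any bounded function $F$ of the trajectory,
\begin{equation}
\label{flux}
\mu[-\dot{\chi}_0 F] = z_\eps \int f_\eps(x,p) \ \E\big[F \mid X_0 = \sqrt{\eps}(x,p)\big] \, \d x \, \d p,
\end{equation}
where
$$
f_\eps(x,p) = -\chi'(x) \, p \, \exp\Big( -\frac{p^2}{2} + \frac{V(0) - V(\sqrt{\eps} x)}{\eps} \Big).
$$
These functions are uniformly bounded, and converge in $L^1$ to $f = -\chi'(x) \, p \, e^{(\omega^2 x^2 - p^2)/2}$. Once normalized, their positive and negative parts satisfy the hypothesis of Proposition~\ref{top}. An integration by parts gives
$$
\int p \, e^{-p^2/2} \kappa(x,p) \, \d p = \int e^{-p^2/2} \, \partial_p \kappa(x,p) \, \d p = \sqrt{\frac{\lambda}{\lambda+\gamma}} \ e^{-\lambda(\lambda+\gamma)x^2/2}.
$$
Since $\lambda(\lambda+\gamma) = \omega^2$, we obtain
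\begin{equation}
\label{transmission}
\int f \kappa = \frac{\lambda}{\omega}, \qquad \int f (1-\kappa) = -\frac{\lambda}{\omega}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\alpha_1, \ldots, \alpha_n > 0$. Let $k_j = k_-$ for odd $j$ and $k_j = k_+$ for even $j$, and set
$$
F = \exp\Big( - \sum_{j=1}^n \alpha_j k_j (\tau_j - \tau_{j-1}) \Big),
$$
with $F = 0$ if $\tau_n = \infty$. Let $F_t$ be the same function of the trajectory shifted by $t$. On any time interval during which $Q < a_+/2$, it is a constant multiple of $e^{\alpha_1 k_- t}$. Moreover, $\chi_t$ vanishes as soon as $Q_t \ge \sqrt{\eps}$. Hence $t \mapsto \chi_t F_t$ is locally Lipschitz, with derivative $(\dot{\chi}_t + \alpha_1 k_- \chi_t) F_t$. Its expectation under $\mu$ is constant, so
\begin{equation}
\label{identity}
\alpha_1 k_- \, \mu[\chi_0 F] = \mu[-\dot{\chi}_0 F].
\end{equation}

We evaluate both sides using Proposition~\ref{regen}. The variable $\tilde{F} = F \1_{\{\tau_n < \zeta\}}$ is a function of $Y$. For a regular law of energy at most $V(0)+1/2$, the bounds (\ref{supH}) and (\ref{dom}) show that $\zeta \ge e^{(V(0)+1)/\eps}$ with high probability. As $k_\pm \ge c e^{-V(0)/\eps}$, it follows that $\E[F - \tilde{F}] \to 0$.

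Let $m$ and $m'$ be the expectations of $\tilde{F}$ when $Y$ starts from $\nu_-$ and from $\nu_+$ respectively. Consider the events in the first part of Proposition~\ref{regen}. On $\cE_-'$, no passage is completed before $S$. On $\cE_+'$, only the first one is, and the shifted trajectory has $\tau_1 = 0$. Since $k_\pm s_\eps \to 0$, shifting the trajectory by $S$ changes $\tilde{F}$ by $o(1)$ in both cases. Therefore
\begin{equation}
\label{mixture}
\E[F] = \P[\cE_-'] \, m + \P[\cE_+'] \, m' + o(1),
\end{equation}
for any such initial law under which $\cE_-' \cup \cE_+'$ has high probability.

By (\ref{start}), every initial law allowed in the theorem satisfies $\E[F] = m + o(1)$. This applies in particular to the law with density $\chi_0/\mu[\chi_0]$ with respect to $\mu$. By (\ref{laplace}), the left side of (\ref{identity}) is thus
$$
z_\eps \Big( \frac{\lambda}{\omega} \, \alpha_1 m + o(1) \Big).
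$$
For the right side, we use (\ref{flux}), and apply (\ref{mixture}) and Proposition~\ref{top} to the positive and negative parts of $f_\eps$. By (\ref{transmission}), the result is
$$
z_\eps \Big( \frac{\lambda}{\omega} \, (m' - m) + o(1) \Big).
$$
We conclude that
$$
m = \frac{m'}{1+\alpha_1} + o(1).
$$

Under $\nu_+$, one has $\tau_1 = 0$. Hence $m' = 1$ if $n = 1$. For $n \ge 2$, the number $m'$ is the analogue of $m$ with the two wells exchanged and with parameters $\alpha_2, \ldots, \alpha_n$. Our assumptions on $V$ are symmetric in the two wells, so by induction on $n$,
$$
\E[F] \longrightarrow \prod_{j=1}^n \frac{1}{1+\alpha_j}.
$$
This is the Laplace transform of $n$ independent exponential variables of mean $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{freq}]
Let $F_t$ now be the indicator that, from time $t$ on, $Q$ visits $[a_+/2,\infty)$ before $(-\infty,a_-/2]$. This process switches from $0$ to $1$ at the beginning of each upcrossing, at a time when $\chi_t = 1$. It can switch back only when $Q_t = a_+/2$, and then $\chi_t = 0$. So $\int_0^t -\dot{\chi}_s F_s \, \d s$ differs from $K(t)$ by a bounded amount. By stationarity, $\mu[K(t)]/t$ converges to $\mu[-\dot{\chi}_0 F_0]$.

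We have $F_0 = 1$ on $\cE_+'$ and $F_0 = 0$ on $\cE_-'$. By (\ref{flux}), Proposition~\ref{top} and (\ref{transmission}), the limit is equivalent to $z_\eps \lambda/\omega$. Comparing with (\ref{laplace}) ends the proof.
\end{proof}

\section{Appendix}

We recall why Proposition~\ref{gibbs} holds. Here $\eps$ is fixed. Confine the plate and the gas to $[-n,n]^3$ by reflecting walls. Given the number of atoms, this is a finite-dimensional Hamiltonian system with elastic reflections. Its Gibbs measure is finite, and so is the flux of this measure through the collision surfaces. By the classical theory of such flows (\cite{mppp}, \cite[Chapter 6]{cfs}), almost every trajectory is defined for all times, with locally finitely many collisions. The flow preserves the Gibbs measure, and is inverted by reversing the velocities. The mean number of collisions per unit time in a given set equals the flux through that set. For collisions with the plate, this flux is $\rho \eps^{-1} |v-P| \varphi(v) \d v$ times the Gibbs law of $X$, in the incoming as well as in the outgoing variables.

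Fix $T$. By stationarity, the expectation of $\sup_{[0,T]} |Q|$ is at most that of $|Q_0| + T|P_0|$, which is bounded in $n$. So the plate stays in a fixed compact set, up to an event of arbitrarily small probability. With probability tending to $1$ as $n \to \infty$, no atom travels between this compact set and the boundary of the cube in time $T$. For atoms that have not hit the plate, in the finite or the infinite gas, this follows from the Gaussian tail of the velocities. For the other ones, it follows from the flux formula. On this event, the finite and the infinite dynamics coincide in the compact set up to time $T$. Letting $n \to \infty$ gives all the assertions of Proposition~\ref{gibbs}, the last one by Fatou's lemma.

\end{document}
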